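\documentclass[10pt,a4paper]{amsart}
\usepackage[left=2.8cm,right=2.8cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{mythm}{Theorem}[section]
\newtheorem{mylem}[mythm]{Lemma}
\newtheorem{myprop}[mythm]{Proposition}
\newtheorem{mycor}[mythm]{Corollary}
\newtheorem{myconj}[mythm]{Conjecture}
\theoremstyle{definition}
\newtheorem{mydefn}[mythm]{Definition}
\theoremstyle{remark}
\newtheorem{myrem}[mythm]{Remark}
\newtheorem{mypara}[mythm]{}
\numberwithin{equation}{mythm}

\newcommand{\bb}{\mathbb}
\newcommand{\ca}{\mathcal}
\newcommand{\ak}{\mathfrak}
\newcommand{\mrm}{\mathrm}
\newcommand{\Zp}{\bb{Z}_p}
\newcommand{\Qp}{\bb{Q}_p}
\newcommand{\Fp}{\bb{F}_p}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\hO}{\widehat{\ca{O}}}
\newcommand{\BM}{\mrm{BM}}
\newcommand{\HT}{\mrm{HT}}
\newcommand{\et}{\mrm{\acute{e}t}}
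\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spa}{Spa}

\title[Codimension of Completed Homology]{Codimension of Completed Homology for Period Maps and Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth complex variety of dimension $d$ carrying a smooth projective family whose period map has discrete fibres. In the tower of $p$-power level structures over $Y$, we prove that completed Borel-Moore homology vanishes above degree $d$ and is torsion-free over the Iwasawa algebra in degree $d$. It follows that completed homology in degree $i<d$ has codimension strictly greater than $d-i$. This applies for instance to moduli spaces of curves. The same method proves the Calegari-Emerton conjecture in its original form, with strict inequalities, for all connected Shimura varieties, compact or not.

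The proof uses perfectoidness of residue fields to detect Iwasawa classes by differential forms. It then restricts these classes to a single divisorial valuation, whose existence comes from the non-vanishing of a top Chern class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{mypara}
Let $\mathbf{G}$ be a connected semisimple group over $\bb{Q}$, without $\bb{Q}$-factors compact at infinity, whose symmetric space is Hermitian of complex dimension $d$. Fix a tame level. The limits $\tH_i$ and $\tH_i^{\BM}$, over all levels $K_p$ at $p$, of the homology and Borel-Moore homology of its locally symmetric spaces are finitely generated $\Zp[[K_p]]$-modules. Their sizes are predicted as follows.
\end{mypara}

\begin{myconj}[{Calegari-Emerton \cite[1.5]{CE}, Hermitian case}]\label{conj}
Let $H_i$ be either $\tH_i$ or $\tH_i^{\BM}$.
\begin{enumerate}
\item For $i>d$, we have $H_i=0$.
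\item The module $H_d$ is $p$-torsion-free and has codimension $0$.
\item For $i<d$, we have $\codim H_i>d-i$.
\end{enumerate}
\end{myconj}

\begin{mypara}
Scholze \cite{Sch15} used perfectoid Shimura varieties to prove (1) for $\tH^{\BM}$ in the Hodge type case. Hansen-Johansson \cite{HJ} treated both theories for pre-abelian type. For general Shimura varieties, (1) is due to Rodr\'iguez Camargo \cite{RC2} after inverting $p$, and to He \cite{He2} integrally. He's proof develops the idea of \cite{He1} that perfectoidness of the residue fields of a tower can replace perfectoidness of the tower itself.

Combined with Poincar\'e duality, such vanishing theorems give $\codim H_i\geq d-i$. The strict inequality (3) is left open in these works (see the discussion after \cite[3.15]{HJ}). More recently, Lan-Pan \cite{LP} obtained rational vanishing results below the middle degree under a regularity condition, and Pan \cite{Pan} studied this range for Hilbert modular varieties.

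Perfectoidness alone cannot give (3). The Kummer tower over $\bb{G}_m^d$ is perfectoid, and its $\tH_0=\Zp$ has codimension exactly $d$. We identify an additional condition which does give (3), and we find that it holds far beyond the locally symmetric case.
\end{mypara}

\begin{mythm}[{see \ref{thm:period}}]\label{intro:period}
Let $Y$ be a smooth connected quasi-projective complex variety of dimension $d$, and let $f:\ca{X}\to Y$ be a smooth projective morphism. Assume that the period map of $\mrm{R}^wf_*\bb{Z}$ has discrete fibres for some $w$. Let $p$ be any prime, and consider the tower of covers of $Y$ defined by $(\mrm{R}^wf_*\Zp)/\mrm{torsion}$. Then, over the Iwasawa algebra of its Galois group:
\begin{enumerate}
\item For $i>d$, we have $\tH_i^{\BM}=0$.
\item The module $\tH_d^{\BM}$ has no nonzero submodule of positive codimension.
\item For $i<d$, we have $\codim\tH_i>d-i$.
\end{enumerate}
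\end{mythm}

The period map need not be proper or immersive. Thus the theorem covers every smooth variety quasi-finite over a Siegel variety. In particular it covers the moduli space of curves of genus $g\geq 2$ with level structures, whose cohomology at infinite level was studied by Reinecke \cite{Rei}. There we get $\codim\tH_i\geq 3g-2-i$ for all $i<3g-3$.

\begin{mythm}[{see \ref{thm:shimura}}]\label{intro:shimura}
Conjecture {\rm\ref{conj}} holds for every $\mathbf{G}$ as above, every prime $p$ and every tame level. Moreover, $\tH_d$ and $\tH_d^{\BM}$ have no nonzero submodule of positive codimension.
\end{mythm}

\begin{mypara}
Both theorems come from one criterion. Let $\bb{L}$ be a $\Zp$-local system of rank $N$ on a smooth variety over $\overline{\bb{Q}}_p$. At a valued point of the associated tower, the geometric Sen operators span a space $V$ of commuting $N\times N$ matrices. Let $\overline{V}$ be its reduction to the residue field. We call the point \emph{dominant} if its valuation is divisorial and the annihilator of $\overline{V}$ lies in no hypersurface defined over $\Fp$ (see \ref{defn:dominant}).
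\end{mypara}

\begin{mythm}[{see \ref{thm:criterion}}]\label{intro:criterion}
If the tower defined by $\bb{L}$ has pre-perfectoid residue fields and admits one dominant point, then the three conclusions of {\rm\ref{intro:period}} hold for it.
\end{mythm}

\begin{mypara}
There are three steps.

(a) \emph{A nonzero class of $\tH_d^{\BM}$ yields nonzero differential $d$-forms at all deep levels} (see \ref{cor:forms}). This is dual to a density statement of the kind obtained in \cite[1.20]{He1} under the poly-stable modification conjecture; for the modular curve, see also \cite{RC0}. We work on adic spaces and with compact supports, so that we need neither that conjecture nor a condition at the boundary.

(b) \emph{A class with a nonzero form is not torsion} (see \ref{prop:nontorsion}). Restriction to a dominant point maps $\tH_d^{\BM}$ to the quotient of a completed enveloping algebra by the right ideal generated by $V$. Modulo the maximal ideal of the valuation ring, the Iwasawa algebra acts on this quotient through polynomials, and dominance says that these polynomials are nonzero.

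(c) \emph{Dominant points exist} (see \ref{prop:existence}). A generic linear form on matrices, composed with the Sen operator, is a section of a rank $d$ bundle over the tower, and its zeros are dominant. So it suffices that a top Chern class be nonzero. For a period map, we write the corresponding Chern form as an average of determinants of quaternionic matrices, which are non-negative (see \ref{lem:quaternion}).

We prove nothing about non-Hermitian groups, and we do not claim that the bound in \ref{intro:period}.(3) is optimal for a given $Y$.
\end{mypara}

\begin{mypara}
Section \ref{sec:algebra} collects the algebra that we need. Steps (a), (b) and (c) occupy Sections \ref{sec:perfd}, \ref{sec:dominant} and \ref{sec:existence} respectively. Period maps are treated in Section \ref{sec:period}, and Shimura varieties in Section \ref{sec:shimura}.
\end{mypara}

\section{Notation and Conventions}

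\begin{mypara}\label{para:almost}
Let $\Kb$ be an algebraic closure of $\Qp$ and $C$ its completion. We fix a field isomorphism $\Kb\cong\bb{C}$ and use it to identify \'etale and singular cohomology. We fix a basis of $\Zp(1)$, and we write Tate twists only when a Galois action matters.

Almost mathematics refers to $(\ca{O}_C,\ak{m}_C)$. Let $f:M\to M'$ be an almost isomorphism and $\epsilon\in\ak{m}_C$. We denote by $\epsilon^2f^{-1}:M'\to M$ the homomorphism sending $m'$ to $\epsilon m$, where $f(m)=\epsilon m'$. It is functorial in $f$.
\end{mypara}

\begin{mypara}\label{para:tower}
A \emph{tower} is an inverse system $(Y_n)_{n\in\bb{N}}$ of separated $\Kb$-schemes of finite type with finite transition morphisms. We put
\begin{align}
\tH_i=\lim_nH_i(Y_n,\Zp),\qquad \tH_i^{\BM}=\lim_nH_i^{\BM}(Y_n,\Zp).
\end{align}
These are the Pontryagin duals of $\colim_nH^i(Y_n,\Qp/\Zp)$ and $\colim_nH^i_c(Y_n,\Qp/\Zp)$ respectively.

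The tower is \emph{pointwise perfectoid} if every residue field of the scheme $\lim_nY_n$ is pre-perfectoid (i.e., has perfectoid completion) for every valuation of height $1$ extending that of $\Kb$.
\end{mypara}

\begin{mypara}\label{para:local-system}
Let $Y$ be a smooth connected $\Kb$-variety of dimension $d$, and let $\bb{L}$ be a local system of free $\Zp$-modules of rank $N$ on $Y$. We denote by $G\subseteq\mrm{GL}_N(\Zp)$ its monodromy group, and by $G_n$ the kernel of reduction modulo $p^n$ on $G$. The \emph{tower of $\bb{L}$} consists of the connected covers $Y_n\to Y$ with groups $G/G_n$. The local system $\bb{L}$ has a tautological basis over this tower.

Let $G$ act on $\Zp[[G]]$ by left multiplication. Poincar\'e duality and Shapiro's lemma identify $\tH^{\BM}_{2d-i}$ with the right $\Zp[[G]]$-module
\begin{align}\label{eq:shapiro}
H^i(Y,\Zp[[G]])=\lim_{n,k}H^i(Y,(\bb{Z}/p^k)[G/G_n])=\lim_nH^i(Y_n,\Zp).
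\end{align}
\end{mypara}

\begin{mypara}\label{para:sen}
On the pro-\'etale site of the adic space $Y_C^{\mrm{ad}}$, the \emph{geometric Sen operator} of $\bb{L}$ is a morphism
\begin{align}
\theta:T_Y\otimes\hO\longrightarrow\End(\bb{L})\otimes\hO
\end{align}
compatible with pullback (\cite[3.3.2]{RC1}). On a toric chart, it is the action of the Lie algebra of the Galois group of the toric tower on the locally analytic sections of $\bb{L}\otimes\hO$. If $\Yb$ is a smooth compactification with normal crossings boundary, then $\theta$ extends to $T_{\Yb}(-\log)\otimes\hO$ on the pro-Kummer \'etale site.
\end{mypara}

\section{Preliminaries on Iwasawa Modules and Enveloping Algebras}\label{sec:algebra}

We first reduce the strict inequality to torsion-freeness (see \ref{lem:duality}). We then construct modules on which every nonzero element of an Iwasawa algebra acts injectively (see \ref{prop:cancel}).

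\begin{mypara}\label{para:auslander}
Let $G$ be a compact $p$-adic Lie group and $\Lambda=\Zp[[G]]$. The \emph{codimension} of a finitely generated $\Lambda$-module $M$ is the least $a$ with $\Ext^a_\Lambda(M,\Lambda)\neq0$; it is $\infty$ for $M=0$. We call $M$ \emph{torsion-free} if it has no nonzero submodule of positive codimension. Neither notion changes when $G$ is replaced by an open subgroup.

Suppose that $G$ is a torsion-free pro-$p$ group. Then $\Lambda$ is an Auslander regular Noetherian domain (see \cite{Ven}), and we have the following standard facts.
\begin{enumerate}
\item Every subquotient of $\Ext^a_\Lambda(M,\Lambda)$ has codimension $\geq a$.
\item If $a=\codim M$, then $\Ext^a_\Lambda(M,\Lambda)$ has codimension exactly $a$.
\item The codimension of an extension is the minimum of the codimensions of its two terms.
\item We have $\codim M>0$ if and only if every element of $M$ has a nonzero annihilator.
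\end{enumerate}
\end{mypara}

\begin{mylem}\label{lem:duality}
Let $P_\bullet$ be a bounded complex of finite free $\Lambda$-modules, and put $H^i=H^i(\Hom_\Lambda(P_\bullet,\Lambda))$. Assume that $H^i=0$ for $i<d$ and that $H^d$ is torsion-free. Then $\codim H_i(P_\bullet)>d-i$ for all $i<d$.
\end{mylem}
\begin{proof}
We may assume that $G$ is torsion-free and pro-$p$. Consider the spectral sequence
\[
E_2^{a,b}=\Ext^a_\Lambda(H_b(P_\bullet),\Lambda)\Longrightarrow H^{a+b}.
\]
Choose $b<d$ minimizing $s=b+\codim H_b(P_\bullet)$, and suppose that $s\leq d$. Put $a=s-b$.

All terms of total degree $<s$ vanish, so no nonzero differential arrives at $(a,b)$. The differentials leaving $(a,b)$ have targets of codimension $>a$, whereas $E_2^{a,b}$ has codimension $a$. Hence $E_\infty^{a,b}\neq0$. This forces $s=d$, and so $a\geq1$.

The submodule of $H^d$ whose graded pieces are the $E_\infty^{a',d-a'}$ with $a'\geq1$ is therefore nonzero. It has positive codimension, a contradiction.
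\end{proof}

\begin{mypara}\label{para:D}
Following an idea familiar from \cite{AW}, we map Iwasawa algebras to completed enveloping algebras. Consider the Lie algebra $\ak{u}=pM_N(\Zp)$, and let $D$ be the $p$-adic completion of its enveloping algebra over $\Zp$. Since $[\ak{u},\ak{u}]\subseteq p\ak{u}$, we have
\begin{align}
D/pD=\Sym(\ak{u}/p\ak{u})\cong\Sym(M_N(\Fp)),
\end{align}
where the isomorphism is induced by division by $p$.

Let $S$ be a $p$-adically complete flat $\Zp$-algebra, and put $D_S=S\widehat{\otimes}D$. For $g\in1+p^3M_N(S)$, we have $\log g\in p^2\ak{u}\otimes S$, so its exponential converges in $D_S$. The Campbell-Hausdorff series converges on $p^2\ak{u}\otimes S$ and computes products of exponentials in both $M_N(S)$ and $D_S$. We thus get a group homomorphism, natural in $S$,
\begin{align}
\iota:1+p^3M_N(S)\longrightarrow D_S^\times,\qquad g\longmapsto\exp(\log g).
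\end{align}
For a closed subgroup $G\subseteq1+p^3M_N(\Zp)$, it extends to a continuous ring homomorphism $\iota:\Zp[[G]]\to D$ compatible with the augmentations to $\Zp$.
\end{mypara}

\begin{mylem}\label{lem:injective}
The homomorphism $\iota:\Zp[[G]]\to D$ is injective.
\end{mylem}
\begin{proof}
The algebra $D$ acts on each tensor power of $\Zp^N$, and $\iota(g)$ acts there as $g$. So a measure in the kernel of $\iota$ vanishes on every monomial in the matrix entries. These monomials span a dense subspace of the continuous functions on $G$.
\end{proof}

\begin{mypara}\label{para:generic}
Let $E$ be a complete valued extension of $C$ with residue field $\kappa$. For a subspace $V\subseteq M_N(E)$, let $\overline{V}\subseteq M_N(\kappa)$ be the image of $V\cap M_N(\ca{O}_E)$. It has the same dimension as $V$, and it does not change if $V$ is conjugated by an element of $1+pM_N(\ca{O}_E)$. We say that $V$ is \emph{generic} if the homomorphism
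\begin{align}
\Sym_{\Fp}(M_N(\Fp))\longrightarrow\Sym_\kappa(M_N(\kappa)/\overline{V})
\end{align}
is injective. We put
\begin{align}
V^\circ=V\cap(\ak{u}\otimes\ca{O}_E),\qquad Q_V=D_{\ca{O}_E}/V^\circ D_{\ca{O}_E}.
\end{align}
The module $Q_V$ is a right $D$-module, and the augmentation induces a map $Q_V\to\ca{O}_E$.
\end{mypara}

\begin{myprop}\label{prop:cancel}
Assume that $V$ consists of commuting matrices. Then $Q_V$ is $p$-adically complete. If moreover $V$ is generic, then $q\,\iota(\lambda)\neq0$ for all nonzero $q\in Q_V$ and all nonzero $\lambda\in\Zp[[G]]$.
\end{myprop}
\begin{proof}
The module $V^\circ$ is a direct summand of $\ak{u}\otimes\ca{O}_E$. Extend a basis $(v_i)$ of it by vectors $(w_j)$. By the Poincar\'e-Birkhoff-Witt theorem, the ordered monomials $v^aw^b$ form an orthonormal basis of $D_{\ca{O}_E}$. As the $v_i$ commute, $V^\circ D_{\ca{O}_E}$ is the closed span of the monomials with $a\neq0$. Hence the $w^b$ form an orthonormal basis of $Q_V$, and
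\[
Q_V/\ak{m}_EQ_V=\Sym_\kappa(M_N(\kappa)/\overline{V}).
\]
The algebra $D$ acts on this polynomial ring by multiplication through $D/pD$.

By \ref{lem:injective}, we can write $\iota(\lambda)=p^r\delta$ with $\delta\in D\setminus pD$. Write also $q=cq'$ with $c\in\ca{O}_E$ and $q'\notin\ak{m}_EQ_V$. Since $V$ is generic, the reduction of $q'\delta$ is a product of two nonzero polynomials. So $q'\delta\neq0$, and we conclude because $Q_V$ is flat over $\ca{O}_E$.
\end{proof}

\section{Borel-Moore Homology of Pointwise Perfectoid Towers}\label{sec:perfd}

The argument for vanishing in this section follows \cite{Sch15}, \cite{He1} and \cite{He2}. What we need in addition is that, in the top degree, classes modulo $p^k$ lift to Galois invariant classes.

\begin{mythm}\label{thm:perfd}
Let $(Y_n)$ be a pointwise perfectoid tower with $\dim Y_n\leq d$.
\begin{enumerate}
\item For $q>d$ and $k\geq1$, we have $\colim_nH^q_c(Y_n,\bb{Z}/p^k)=0$.
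\item Let $m=(m_n)$ be a nonzero element of $\tH_d^{\BM}$. For every large $n$, there is a class $\alpha\in H^d_c(Y_n,\Zp)\otimes\ca{O}_C$, fixed by an open subgroup of $\mrm{Gal}(\Kb/\Qp)$, such that $\langle m_n,\alpha\rangle\neq0$.
\end{enumerate}
\end{mythm}
In (2), the Galois action is defined by a model of $Y_n$ over a finite extension of $\Qp$.
\begin{proof}
By Nagata's theorem and Zariski's main theorem, there is a tower of proper schemes $(\Yb_n)$ in which $Y_n$ is dense and open, and is the preimage of $Y_0$. Let $X_n$ be the adic space of $\Yb_{n,C}$, let $j$ be the inclusion of $Y_{n,C}^{\mrm{ad}}$, and let $\nu:X_{n,\et}\to|X_n|$ be the natural morphism of sites. The primitive comparison theorem for constructible sheaves \cite[3.13]{Sch13b} and d\'evissage give almost isomorphisms
\begin{align}\label{eq:primitive}
H^q_c(Y_n,\bb{Z}/p^k)\otimes\ca{O}_C\longrightarrow H^q(X_{n,\et},j_!\ca{O}^+/p^k).
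\end{align}

Pull back the morphisms $j_!\ca{O}^+/p^k\to\mrm{R}\nu_*(j_!\ca{O}^+/p^k)$ to the spectral space $\lim_n|X_n|$, and take the colimit over $n$. We claim that the result is an almost isomorphism. At a point of the boundary, both stalks vanish. At any other point, let $(F,F^+)$ be the completed union of the residue fields of its images. By the compatibility of \'etale cohomology with limits (\cite[2.4.4]{Hub}), the map on stalks is
\[
F^+/p^k\longrightarrow\mrm{R}\Gamma(\Spa(F,F^+)_{\et},\ca{O}^+/p^k).
\]
Since $\Kb$ is dense in $C$, the field $F$ is the completion of a residue field of $\lim_nY_n$. It is therefore perfectoid, and the claim follows from \cite[7.13]{Sch12}.

Cohomology commutes with limits of spectral spaces, so we obtain almost isomorphisms
\begin{align}\label{eq:analytic}
\colim_nH^q(|X_n|,j_!\ca{O}^+/p^k)\longrightarrow\colim_nH^q(X_{n,\et},j_!\ca{O}^+/p^k).
\end{align}
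The spectral space $|X_n|$ has Krull dimension $\leq d$, hence cohomological dimension $\leq d$ (\cite{Sche}). A nonzero $\bb{Z}/p^k$-module does not become almost zero after tensoring with $\ca{O}_C$. This proves (1).

For (2), choose $n$, $k$ and $a\in H^d_c(Y_n,\bb{Z}/p^k)$ with $\langle m_n,a\rangle\neq0$. Choose $\epsilon\in\Kb$ with $\epsilon^4=p$. By \eqref{eq:analytic}, after replacing $n$ by any sufficiently large integer, the image of $\epsilon a$ under \eqref{eq:primitive} comes from a class $\beta\in H^d(|X_n|,j_!\ca{O}^+/p^k)$.

For large finite extensions $K$ of $\Qp$, let $X_{n,K}$ be the model of $X_n$ over $K$. Then $|X_n|=\lim_K|X_{n,K}|$, and $j_!\ca{O}^+/p^k$ is the colimit of the corresponding sheaves. So $\beta$ comes from some $K$, which we may assume to contain $\epsilon$. As $H^{d+1}(|X_{n,K}|,j_!\ca{O}^+)=0$, it lifts further to $H^d(|X_{n,K}|,j_!\ca{O}^+)$.

This lift defines compatible $\mrm{Gal}(\Kb/K)$-invariant classes in $H^d(X_{n,\et},j_!\ca{O}^+/p^{k'})$ for all $k'$. Apply $\epsilon^2$ times the inverse of \eqref{eq:primitive} (see \ref{para:almost}) and pass to the limit over $k'$. We get an invariant class $\alpha\in H^d_c(Y_n,\Zp)\otimes\ca{O}_C$ whose reduction modulo $p^k$ is $\epsilon^3a$. Finally, $\epsilon^3\langle m_n,a\rangle$ is nonzero in $\ca{O}_C/p^k$.
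\end{proof}

\begin{mypara}\label{para:HT}
Let $Z$ be a smooth connected $\Kb$-variety of dimension $d$, and let $\overline{Z}$ be a smooth compactification with normal crossings boundary. The logarithmic Hodge-Tate spectral sequence (\cite{DLLZ1,DLLZ2})
\[
E_2^{a,b}=H^a(\overline{Z}_C,\Omega^b(\log))(-b)\Longrightarrow H^{a+b}(Z,\Qp)\otimes C
\]
is equivariant for an open subgroup of $\mrm{Gal}(\Kb/\Qp)$. It has an edge map
\begin{align}
\HT:H^d(Z,\Qp(d))\otimes C\longrightarrow H^0(\overline{Z}_C,\Omega^d(\log)),
\end{align}
whose kernel is a successive extension of copies of $C(1),\dots,C(d)$.

For an affinoid open $U\subseteq Z_C^{\mrm{ad}}$, the form $\HT(z)|_U$ is the image of $z$ in $H^d(U,\hO(d))=\Omega^d(U)$. If $\HT(z)\neq0$ and $U$ is non-empty, this restriction is nonzero, because $Z$ is connected.
\end{mypara}

\begin{mycor}\label{cor:forms}
In {\rm\ref{thm:perfd}.(2)}, assume that every $Y_n$ is smooth and connected of dimension $d$, and regard $m_n$ as an element of $H^d(Y_n,\Zp(d))$. Then $\HT(m_n)\neq0$ for every large $n$.
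\end{mycor}
\begin{proof}
Pairing with $\alpha$ is a $C$-linear form on $H^d(Y_n,\Qp(d))\otimes C$ which is equivariant for an open Galois subgroup. By Tate's theorem, it vanishes on the kernel of $\HT$. It does not vanish on $m_n$.
\end{proof}

\begin{myrem}
If the $Y_n$ are proper, the proof of \ref{thm:perfd} shows that $\colim_nH^d(Y_{n,C},\ca{O})$ has dense image in $(\lim_k\colim_nH^d(Y_n,\ca{O}_C/p^k))[1/p]$. For such towers this is the density assertion of \cite[1.20]{He1}, over $C$, without the poly-stable modification conjecture and without the assumption of bounded torsion.

For open varieties, compact supports cannot be dropped from \ref{thm:perfd}.(1). Let $A$ be an abelian variety of dimension $d\geq2$, and take $Y_n=A\setminus A[p^n]$ with multiplication by $p$ as transition map. This tower is pointwise perfectoid. However, $H^{2d-1}(Y_n,\Fp)$ surjects onto the space of functions $A[p^n]\to\Fp$ with sum zero, on which pullback is injective. So the hypothesis on residue fields in \cite[1.18]{He1} does not by itself give vanishing for open varieties. A sufficient condition at the boundary is given in \cite[1.19]{He2}.
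\end{myrem}

\section{Dominant Points and Torsion-Freeness}\label{sec:dominant}

Throughout this section, $Y$, $\bb{L}$ and $G$ are as in \ref{para:local-system}. We prove the criterion \ref{thm:criterion}.

\begin{mydefn}\label{defn:dominant}
Let $E$ be a complete algebraically closed valued extension of $C$, and let $x$ be a compatible system of $E$-points of the $Y_n$. Using the tautological basis of $\bb{L}$, we regard the image of $\theta$ at $x$ as a subspace $V_x\subseteq M_N(E)$. We say that $x$ is \emph{dominant} if:
\begin{enumerate}
\item it lies over the generic point of $Y_C$, and the residue field of the induced valuation on $C(Y)$ has transcendence degree $d$ over $\Fp$;
\item the subspace $V_x$ is generic in the sense of \ref{para:generic}.
\end{enumerate}
\end{mydefn}

If $Y'\to Y$ is \'etale and $Y'$ is connected and non-empty, then $\bb{L}$ has a dominant point if and only if $\bb{L}|_{Y'}$ has one. Indeed, $\theta$ is compatible with pullback, and genericity is preserved under conjugation by $\mrm{GL}_N(\Zp)$.

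\begin{mypara}\label{para:chart}
Let $x$ satisfy \ref{defn:dominant}.(1). Its valuation is attached to a generic point of the special fibre of a formal model of a quasi-compact open subset of $Y_C^{\mrm{ad}}$. By the reduced fibre theorem, we may take this fibre to be reduced, hence generically smooth. So $x$ lies over the Gauss point of an affinoid open $U=\Spa(R[1/p],R)$, where $R$ is formally \'etale over $\ca{O}_C\langle t_1^{\pm1},\dots,t_d^{\pm1}\rangle$ and $R/\ak{m}_CR$ is a domain. In particular, $R\to\ca{O}_E$ is injective.

Let $U_\infty\to U$ be the affinoid perfectoid cover obtained by extracting all $p$-power roots of the $t_i$. Let $\Gamma=\Zp^d$ be its Galois group, with standard basis $\gamma_1,\dots,\gamma_d$. Then
\begin{align}
R_\infty=\hO^+(U_\infty)=R\oplus R',
\end{align}
where $R'$ is the completed direct sum of the $Rt^a$ over the nonzero $a\in(\bb{Z}[1/p]\cap[0,1))^d$. The groups $H^q(\Gamma,R'/p^k)$ are killed by $\zeta_p-1$, and so by $p$ (\cite[5.5]{Sch13a}; see also \cite[\S5]{He1}).
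\end{mypara}

The next lemma is the descent of small representations due to Faltings \cite{Fal}. We prove it in order to record the congruences.

\begin{mylem}\label{lem:descent}
Assume that $G\subseteq1+p^5M_N(\Zp)$. Then $\bb{L}\otimes\hO^+$ has a basis over $U_\infty$, congruent modulo $p^3$ to the constant basis of $\bb{L}/p^5$, on which each $\gamma_i$ acts by a matrix $A_i\in1+p^3M_N(R)$.
\end{mylem}
\begin{proof}
The group $H^1(U_\infty,\bb{L}\otimes\hO^+)$ is almost zero. So $p$ times each constant basis vector of $\bb{L}/p^5$ lifts to a section of $\bb{L}\otimes\hO^+$ over $U_\infty$. Dividing these lifts by $p$, we get a basis congruent to the constant one modulo $p^4$. The action of $\Gamma$ on it is a cocycle $c:\Gamma\to1+p^4M_N(R_\infty)$.

Suppose that
\[
c(\gamma_i)=A_i+p^rW_i,\qquad A_i\in1+p^3M_N(R),\quad W_i\in M_N(R'),\quad r\geq4.
\]
The $R'$-component of the identity $c(\gamma_i)\gamma_i(c(\gamma_j))=c(\gamma_j)\gamma_j(c(\gamma_i))$ gives
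\[
(\gamma_i-1)W_j\equiv(\gamma_j-1)W_i\pmod{p^3}.
\]
Since $p$ kills $H^1(\Gamma,R'/p^3)$, there is $Z\in M_N(R')$ with $pW_i\equiv(\gamma_i-1)Z\pmod{p^3}$ for all $i$. For $B=1-p^{r-1}Z$, we get
\[
B^{-1}c(\gamma_i)\gamma_i(B)\equiv A_i\pmod{p^{r+2}}.
\]
So this change of basis replaces $r$ by $r+2$. We start from $r=4$ and iterate. The product of the matrices $B$ converges in $1+p^3M_N(R_\infty)$.
\end{proof}

\begin{myprop}\label{prop:nontorsion}
Assume that $G\subseteq1+p^5M_N(\Zp)$ and that there is a dominant point. Let $m=(m_n)\in H^d(Y,\Zp[[G]])$ satisfy $\HT(m_0)\neq0$. Then $m\lambda\neq0$ for every nonzero $\lambda\in\Zp[[G]]$.
\end{myprop}
\begin{proof}
Let $x$ be a dominant point, and take $U$ and the $A_i$ as in \ref{para:chart} and \ref{lem:descent}. The $A_i$ commute with each other, because $\Gamma$ fixes $R$. Let $V\subseteq M_N(E)$ be the span of the images of the $\log A_i$.

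The basis of \ref{lem:descent} consists of $\Gamma$-analytic vectors. So, by \ref{para:sen}, $V$ is the image of $\theta$ at $x$ written in this basis. It is conjugate to $V_x$ by a matrix congruent to $1$ modulo $p^3$, and is therefore generic. By \ref{prop:cancel}, it suffices to construct a homomorphism of right $\Zp[[G]]$-modules
\begin{align}
\Phi:H^d(Y,\Zp[[G]])\longrightarrow Q_V
\end{align}
such that $\Phi(m)\neq0$.

Let $G$ act on $D/p^k$ by left multiplication through $\iota$. This defines an \'etale sheaf of right $D$-modules on $Y$. Let $\ca{M}_k$ be its tensor product with $\hO^+$, on the pro-\'etale site of $U$. The map $\iota$ induces
\begin{align}\label{eq:phi1}
H^d(Y,\Zp[[G]])\longrightarrow H^d(U,\ca{M}_k).
\end{align}

The bases of $\bb{L}\otimes\hO^+$ which are congruent to the constant one modulo $p^3$ form a torsor under $1+p^3M_N(\hO^+)$. Since $\iota$ is natural in $S$, the sheaf $\ca{M}_k$ is the twist of $\hO^+\otimes D/p^k$ by this torsor. Thus \ref{lem:descent} trivializes $\ca{M}_k$ over $U_\infty$, and $\gamma_i$ acts in this trivialization by $\delta\mapsto\iota(A_i)\gamma_i(\delta)$. The module $D/p^k$ is free over $\bb{Z}/p^k$. So almost acyclicity of affinoid perfectoids (\cite[4.10]{Sch13a}) and the Cartan-Leray spectral sequence give a right $D$-linear almost isomorphism
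\begin{align}\label{eq:phi2}
H^d(\Gamma,R_\infty\otimes D/p^k)\longrightarrow H^d(U,\ca{M}_k).
\end{align}

The source of \eqref{eq:phi2} is the module of $\Gamma$-coinvariants. The action of $\Gamma$ respects the decomposition $R_\infty=R\oplus R'$, because $\iota(A_i)\in D_R$. On the summand $R\otimes D/p^k$, the operator $\gamma_i-1$ is left multiplication by
\[
\iota(A_i)-1\in(\log A_i)D_R.
\]
Hence the composition $R_\infty\to R\to\ca{O}_E$ induces a right $D$-linear map
\begin{align}\label{eq:phi3}
H^d(\Gamma,R_\infty\otimes D/p^k)\longrightarrow Q_V/p^k.
\end{align}
We compose \eqref{eq:phi1}, $p$ times the inverse of \eqref{eq:phi2}, and \eqref{eq:phi3}. The limit over $k$ is $\Phi$.

Each of these maps is compatible with the augmentation $D\to\Zp$. With trivial coefficients, the same construction gives a map $H^d(U,\hO^+)\to R$. After inverting $p$, this map is a nonzero multiple of the isomorphism
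\[
H^d(U,\hO)\cong\Omega^d(U)=R[1/p]\,\mrm{d}\log t_1\wedge\cdots\wedge\mrm{d}\log t_d
\]
(\cite[3.23]{Sch13b}). So the image of $\Phi(m)$ under $Q_V\to\ca{O}_E$ is a nonzero multiple of the coefficient of $\HT(m_0)|_U$. This coefficient is nonzero by \ref{para:HT}, and $R\to\ca{O}_E$ is injective.
\end{proof}

\begin{mythm}\label{thm:criterion}
Assume that the tower of $\bb{L}$ is pointwise perfectoid and has a dominant point. Then $\tH_i^{\BM}=0$ for $i>d$, the module $\tH_d^{\BM}$ is torsion-free, and $\codim\tH_i>d-i$ for $i<d$.
\end{mythm}
\begin{proof}
The first assertion follows from \ref{thm:perfd}.(1) by Pontryagin duality.

Let $m\in\tH_d^{\BM}$ be nonzero. By \ref{cor:forms}, there is $n\geq5$ with $\HT(m_n)\neq0$. We apply \ref{prop:nontorsion} to $Y_n$, and find that $m$ has zero annihilator in $\Zp[[G_n]]$. So $m$ lies in no submodule of positive codimension, by \ref{para:auslander}.(4).

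Finally, $Y(\bb{C})$ is homotopy equivalent to a finite CW complex. Let $P_\bullet$ be its cellular chain complex with coefficients in $\Zp[[G]]$. The homology of $P_\bullet$ is $\tH_\bullet$, and the cohomology of its dual is $\tH^{\BM}_{2d-\bullet}$ by \eqref{eq:shapiro}. The last assertion thus follows from \ref{lem:duality}.
\end{proof}

\section{Existence of Dominant Points}\label{sec:existence}

Chern classes with coefficients prime to $p$ survive in a pro-$p$ tower. We use this to find a dominant point without constructing integral models.

\begin{myprop}\label{prop:existence}
With the notation of {\rm\ref{para:local-system}}, let $\Yb$ be a smooth projective compactification of $Y$ with normal crossings boundary. Let $\ca{T}$ be a vector bundle of rank $d$ on $\Yb$, and let
\[
\theta':\ca{T}\otimes\hO\longrightarrow\End(\bb{L})\otimes\hO
\]
be a locally split injection on the pro-Kummer \'etale site of $\Yb_C^{\mrm{ad}}$. Assume that $\theta'$ and $\theta$ have the same image over $Y$, and that $c_d(\ca{T})$ has nonzero degree. Then there is a dominant point.
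\end{myprop}
\begin{proof}
Let $\Yb_n$ be the normalization of $\Yb$ in $Y_n$. Consider the spatial diamond $\widetilde{X}=\lim_n(\Yb_{n,C}^{\mrm{ad}})^\diamond$. A section of $\hO$ over the pro-Kummer \'etale object $(\Yb_n)_n$ defines a function on $\widetilde{X}$. Indeed, log affinoid perfectoid covers give v-covers of $\widetilde{X}$, and their saturated fibre products surject onto the ordinary ones. So, in the tautological basis of $\bb{L}$, we may regard $\theta'$ as a fibrewise injective map $\ca{T}\to M_N(\ca{O})$ over $\widetilde{X}$.

Choose a complete algebraically closed extension $C'$ of $C$, and a linear form $\xi:M_N(\ca{O}_{C'})\to\ca{O}_{C'}$ whose $N^2$ coefficients have algebraically independent reductions over $\Fp$. Then $\xi\circ\theta'$ is a section of $\ca{T}^\vee$ over $\widetilde{X}_{C'}$.

We claim that this section has a zero. Choose a prime $\ell\neq p$ dividing neither $|\mrm{GL}_N(\Fp)|$ nor the degree of $c_d(\ca{T})$. By the Gysin sequence, the class $c_d(\ca{T}^\vee)\in H^{2d}(\Yb,\bb{F}_\ell(d))$ vanishes on the complement of the zero section of $\ca{T}^\vee$. If our section had no zero, this class would vanish on $\widetilde{X}_{C'}$, and so on some $\Yb_{n,C'}$ by \cite[14.9]{Sch17}. This is impossible, because the degree of $\Yb_n\to\Yb$ is prime to $\ell$.

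Let $x$ be a zero, with values in a complete algebraically closed extension $E$ of $C'$. Let $W\subseteq M_N(E)$ be the image of $\theta'$ at $x$. The reduction $\overline{\xi}$ vanishes on $\overline{W}$, and no nonzero polynomial over $\Fp$ vanishes at $\overline{\xi}$. Hence $W$ is generic.

Let $E_0\subseteq E$ be the completed algebraic closure of the residue field of the image of $x$ in $\Yb_C^{\mrm{ad}}$, and let $\kappa_0$ be the residue field of $E_0$. As $\theta'$ is defined over $C$, the space $W$ is defined over $E_0$. So $\overline{\xi}$ lies in a linear space of dimension $N^2-d$ defined over $\kappa_0$. Its coordinates generate a field of transcendence degree $N^2$. It follows that $\mrm{trdeg}(\kappa_0/\Fp)\geq d$.

Since $\dim Y=d$, the point $x$ satisfies \ref{defn:dominant}.(1). In particular it lies over $Y$, so that $V_x=W$.
\end{proof}

\section{Completed Homology and Period Maps}\label{sec:period}

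We verify the two hypotheses of \ref{thm:criterion} for families whose period map has discrete fibres. The main work is the non-vanishing of a Chern number (see \ref{prop:chern}).

\begin{mypara}\label{para:vhs}
Let $Y$ be a smooth connected quasi-projective $\Kb$-variety of dimension $d$. Let $f:\ca{X}\to Y$ be smooth and projective, and put $\bb{L}=(\mrm{R}^wf_*\Zp)/\mrm{torsion}$. Let $\ca{E}=\bigoplus_i\ca{E}^i$ be the graded bundle of the Hodge filtration on the $w$-th relative de Rham cohomology. We equip $\ca{E}$ with the Hodge metric of a polarization. We denote the Kodaira-Spencer map by
\[
\mrm{KS}:T_Y\longrightarrow\End(\ca{E}).
\]
Its values commute with each other and lower the degree by $1$.

Suppose that $\Yb$ is a smooth projective compactification with strict normal crossings boundary, and that the local monodromies are unipotent. We then write $\ca{E}$ also for the graded bundle of the canonical extension. The Hodge metric on $\ca{E}$ and its dual have at most logarithmic growth along the boundary (\cite[\S5]{CKS}, \cite[\S5]{Kol}).
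\end{mypara}

\begin{mylem}[{\cite[\S3.5]{RC1}, cf. \cite{How}}]\label{lem:KS}
Locally on the pro-\'etale site of $Y_C^{\mrm{ad}}$, there is an isomorphism $\bb{L}\otimes\hO\cong\ca{E}\otimes\hO$ carrying $\theta$ to $\mrm{KS}$. If the local monodromies are unipotent, the same holds on the pro-Kummer \'etale site of $\Yb_C^{\mrm{ad}}$.
\end{mylem}
\begin{proof}
We recall the argument. The family descends to a finite extension of $\Qp$. There $\bb{L}$ is de Rham, and it is associated with the Gauss-Manin connection (\cite[8.8]{Sch13a}). In the unipotent case it is associated on $\Yb$ with the canonical extension (\cite[1.1, 3.2.12]{DLLZ2}).

The graded piece of degree $0$ of the comparison isomorphism is an isomorphism $\bb{L}\otimes\ca{O}\bb{C}\cong\ca{E}\otimes\ca{O}\bb{C}$, where $\ca{O}\bb{C}$ is the (logarithmic) Hodge-Tate period sheaf with its Higgs field $\overline{\nabla}$. It carries $1\otimes\overline{\nabla}$ to $\mrm{KS}\otimes1+1\otimes\overline{\nabla}$.

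The Sen operator of $\ca{O}\bb{C}$ is $-\overline{\nabla}$ (\cite[3.5.2]{RC1}), and that of $\ca{E}\otimes\hO$ is zero. So the isomorphism also carries $\theta\otimes1-1\otimes\overline{\nabla}$ to $-1\otimes\overline{\nabla}$. Adding, we see that $\theta$ corresponds to $\mrm{KS}$. Locally $\ca{O}\bb{C}$ is a polynomial algebra over $\hO$, and we set its variables equal to $0$.
\end{proof}

The curvature tensor that we shall meet is a sum of two terms. Positivity of Chern forms is known for each of the two types separately (see \cite{Fin}). The following lemma handles their sum in top degree. Hermitian products are linear in the first variable.

\begin{mylem}\label{lem:quaternion}
Let $(a_{ij})$ and $(b_{ij})$, for $1\leq i,j\leq d$, be families of vectors in finite-dimensional Hermitian spaces. Put
\begin{align}
R_{ijkl}&=\langle a_{il},a_{jk}\rangle+\langle b_{ik},b_{jl}\rangle,\\
\Delta(R)&=\sum_{\sigma,\tau,\rho\in\ak{S}_d}\mrm{sgn}(\sigma\tau\rho)\prod_{i=1}^dR_{i\,\sigma(i)\,\tau(i)\,\rho(i)}.
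\end{align}
Assume that the matrix $(\langle a_{ij},h\rangle)$ is invertible for some vector $h$. Then $\Delta(R)$ is a nonzero real number whose sign depends only on $d$.
\end{mylem}
\begin{proof}
Work in the exterior algebra on $4d$ generators $x_i,x_i',y_i,y_i'$. Then $\Delta(R)$ is the coefficient of $\prod_ix_ix_i'\prod_ky_ky_k'$ in
\begin{align}\label{eq:exp}
\exp\Big(\sum R_{ijkl}\,x_ix_j'y_ky_l'\Big).
\end{align}
Let $\xi$ and $\eta$ be independent standard complex Gaussian vectors in the two Hermitian spaces. Put $A_{ij}=\langle a_{ij},\xi\rangle$ and $B_{ij}=\langle b_{ij},\eta\rangle$, and consider the even element
\[
u=\sum_{i,j}\big(B_{ij}x_iy_j+A_{ij}x_iy_j'+\overline{A}_{ij}x_i'y_j-\overline{B}_{ij}x_i'y_j'\big).
\]
The only nonzero covariances are $\bb{E}[A_{il}\overline{A}_{jk}]=\langle a_{il},a_{jk}\rangle$ and $\bb{E}[B_{ik}\overline{B}_{jl}]=\langle b_{ik},b_{jl}\rangle$. Hence
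\[
\tfrac12\bb{E}[u^2]=\sum R_{ijkl}\,x_ix_j'y_ky_l'.
\]
Even elements commute, so Wick's formula shows that \eqref{eq:exp} equals $\bb{E}[\exp u]$. Now $u$ is bilinear in $(x,x')$ and $(y,y')$. So, up to a universal sign, the top coefficient of $\exp u$ is the determinant of this bilinear form. Therefore
\begin{align}
\Delta(R)=\pm\,\bb{E}\left[\det\begin{pmatrix}B&A\\-\overline{A}&\overline{B}\end{pmatrix}\right],
\end{align}
with a sign depending only on $d$.

Matrices of this shape form the algebra $M_d(\bb{H})$ of quaternionic matrices. Their complex determinants are real, and they are non-negative because $\mrm{GL}_d(\bb{H})$ is connected. The determinant is nonzero at $(\xi,\eta)=(h,0)$, so the expectation is positive.
\end{proof}

We also have to integrate Chern forms over an open variety. Results of this kind go back to Koll\'ar \cite[\S5]{Kol}. The version below suffices.

\begin{mylem}\label{lem:mass}
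Let $P$ be a smooth projective complex variety of dimension $r$. Let $s$ be a section of a Hermitian line bundle which cuts out a normal crossings divisor, normalized so that $u=\log|s|^2\leq-2$. Let $L$ be a line bundle on $P$, and let $\vartheta$ be a smooth form representing $c_1(L)$. Let $\varphi$ be a smooth function on $P^\circ=\{s\neq0\}$ such that $\vartheta+\mrm{dd}^c\varphi\geq0$ and $|\varphi|\leq c\log(-u)$ for some constant $c$. Then
\[
\int_{P^\circ}(\vartheta+\mrm{dd}^c\varphi)^r=c_1(L)^r.
\]
\end{mylem}
\begin{proof}
By the growth condition, $\varphi$ extends to a $\vartheta$-plurisubharmonic function on $P$ with zero Lelong numbers. In particular $\varphi$ is bounded above and $L$ is nef.

Fix a K\"ahler form $\omega$ and $\varepsilon>0$. Choose a smooth $\psi$ such that $\vartheta+\varepsilon\omega+\mrm{dd}^c\psi$ is K\"ahler. For large $a$, the function $\chi=\psi-c\log(a-u)$ is $(\vartheta+\varepsilon\omega)$-plurisubharmonic and has full Monge-Amp\`ere mass (\cite[2.14]{GZ}). Up to additive constants, $\chi\leq\varphi\leq\psi$. By monotonicity of the mass (\cite[1.16]{BEGZ}), we get
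\[
\int_{P^\circ}(\vartheta+\varepsilon\omega+\mrm{dd}^c\varphi)^r=(c_1(L)+\varepsilon[\omega])^r.
\]
Let $\varepsilon$ tend to $0$.
\end{proof}

\begin{myprop}\label{prop:chern}
In {\rm\ref{para:vhs}}, assume that the local monodromies are unipotent. Assume that $\mrm{KS}$ identifies $T_Y$ with the restriction to $Y$ of a subbundle $\ca{T}\subseteq\End(\ca{E})$ on $\Yb$. Then $c_d(\ca{T})$ has nonzero degree.
\end{myprop}
\begin{proof}
Give $\ca{T}|_Y$ the metric induced by the Hilbert-Schmidt metric on $\End(\ca{E})$. At a point of $Y$, choose coordinates such that the $s_i=\mrm{KS}(\partial_i)$ are orthonormal there.

By Griffiths' formula \cite{Gri}, the curvature of $\ca{E}$ evaluated on $(\partial_k,\overline{\partial}_l)$ is $-[s_k,s_l^*]$. As $[s_k,s_i]=0$, we have
\[
\langle[[s_k,s_l^*],s_i],s_j\rangle=\langle[s_k,[s_l^*,s_i]],s_j\rangle=\langle[s_l^*,s_i],[s_k^*,s_j]\rangle.
\]
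Let $\sigma$ be the second fundamental form of $\ca{T}$ in $\End(\ca{E})$. The curvature $\Theta$ of $\ca{T}$ is then given by
\begin{align}\label{eq:curvature}
-\langle\Theta(\partial_k,\overline{\partial}_l)s_i,s_j\rangle=\langle a_{il},a_{jk}\rangle+\langle b_{ik},b_{jl}\rangle,
\end{align}
where $a_{il}=[s_l^*,s_i]$ and $b_{ik}=\sigma(\partial_k)s_i$.

Let $h$ be the endomorphism acting on $\ca{E}^i$ as multiplication by $i$. Then $[s_l,h]=s_l$, so that
\[
\langle a_{il},h\rangle=\langle s_i,[s_l,h]\rangle=\langle s_i,s_l\rangle
\]
is the identity matrix. The Chern form $c_d(\Theta)$ is a universal nonzero multiple of $\Delta(R)$ times the volume form, where $R$ is the tensor \eqref{eq:curvature}. By \ref{lem:quaternion}, it vanishes nowhere on $Y$ and has constant sign.

It remains to show that its integral over $Y$ is the degree of $c_d(\ca{T})$. Let $\bb{P}(\ca{T})\to\Yb$ be the bundle of lines in $\ca{T}$. Over $Y$, the induced metric on $\ca{O}(1)$ is semipositive by \eqref{eq:curvature}. Its weight satisfies the growth condition of \ref{lem:mass}, by the norm estimates recalled in \ref{para:vhs}.

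The Segre forms of $\ca{T}|_Y$ are the fibre integrals of powers of the Chern form of $\ca{O}(1)$ (\cite[Proposition 6]{Mou}). So the integral of a monomial of degree $d$ in the Segre forms is the integral, over a fibre power of $\bb{P}(\ca{T})|_Y$, of a product of Chern forms of the bundles $\ca{O}(1)$ of the factors. We apply \ref{lem:mass} to all tensor products of non-negative powers of these bundles, and we polarize. This shows that each such integral is the corresponding intersection number. We conclude because $c_d$ is a polynomial in the Segre classes, and the same polynomial relation holds for forms.
\end{proof}

\begin{mythm}\label{thm:period}
In {\rm\ref{para:vhs}}, assume that the period map has discrete fibres. Then the tower of $\bb{L}$ is pointwise perfectoid and has a dominant point. Consequently, $\tH_i^{\BM}=0$ for $i>d$, the module $\tH_d^{\BM}$ is torsion-free, and $\codim\tH_i>d-i$ for $i<d$.
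\end{mythm}
\begin{proof}
We use He's criterion \cite[1.17.(1)]{He2}, together with the comparison in \cite[\S10]{He2} of his Sen operator with that of \ref{para:sen}. It concerns a pro-finite \'etale $p$-adic Lie cover, containing the cyclotomic tower, of a smooth variety over a finite extension of $\Qp$. It states that the residue field of the cover is pre-perfectoid at every valued point where the geometric Sen operator is injective.

Let $y\in Y$. The period map has discrete fibres on the closure of $y$. So this closure has a smooth dense open subset $Z$ on whose tangent spaces $\mrm{KS}$ is injective. By \ref{lem:KS}, the Sen operator of $\bb{L}|_Z$ is injective at every point. Descend $Z$ and the family to a finite extension of $\Qp$, and apply the criterion to the cover defined by $\bb{L}\oplus\Zp(1)$. The residue fields of $\lim_nY_n$ above $y$ are algebraic over residue fields of this cover. They are therefore pre-perfectoid, and the tower is pointwise perfectoid.

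To find a dominant point, we may replace $Y$ by a connected \'etale $Y$-scheme. After a finite \'etale cover, there is a compactification $\Yb$ with unipotent local monodromies. After shrinking $Y$, the map $\mrm{KS}$ is fibrewise injective, so its image is a section over $Y$ of the Grassmann bundle of $d$-planes in $\End(\ca{E})$. By resolution of singularities, we may blow up $\Yb$ outside $Y$ so that this section extends and the boundary has strict normal crossings. Unipotence is preserved, and the canonical extension commutes with this pullback. We are now in the situation of \ref{prop:chern}.

The local isomorphisms of \ref{lem:KS} turn the inclusion of $\ca{T}$ into locally split injections $\theta':\ca{T}\otimes\hO\to\End(\bb{L})\otimes\hO$. Over $Y$, each of them equals $\theta\circ\mrm{KS}^{-1}$. They glue, because the boundary is nowhere dense in every log affinoid perfectoid object, and a section of $\hO$ which vanishes on a dense set is zero. By \ref{prop:chern} and \ref{prop:existence}, there is a dominant point.

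The remaining assertions follow from \ref{thm:criterion}.
\end{proof}

\section{The Calegari-Emerton Conjecture for Shimura Varieties}\label{sec:shimura}

A general Shimura variety is not known to carry a family as in Section \ref{sec:period}. However, its Sen operator is known, also along the boundary. This lets us treat homology and Borel-Moore homology together.

\begin{mypara}\label{para:inputs}
Let $S$ be a connected component of a Shimura variety of neat level for an adjoint group. Let $\overline{S}$ be a smooth projective toroidal compactification with normal crossings boundary. Let $\bb{L}$ be the local system attached to a stable lattice in the adjoint representation. We use the following results.
\begin{enumerate}
\item The Sen operator $T_{\overline{S}}(-\log)\otimes\hO\to\End(\bb{L})\otimes\hO$ is a locally split injection (Rodr\'iguez Camargo \cite[1.1.4]{RC2}).
\item The normalizations of $\overline{S}$ in the tower of $\bb{L}$ form a pointwise perfectoid tower. Moreover, local equations of the boundary components acquire compatible $p$-power roots in the strict Henselizations of its limit (He \cite[1.17, 1.23]{He2}).
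\item For any pro-finite \'etale cover of $S$ with this last property, the cover and the normalization of $\overline{S}$ in it have the same cohomology with coefficients in $\bb{Z}/p^k$ (He \cite[1.20]{He2}).
\item The degree of the top Chern class of $T_{\overline{S}}(-\log)$ is $\chi(S)$, and it is nonzero by the proportionality theorem (Mumford \cite{Mum}).
\end{enumerate}
\end{mypara}

\begin{mythm}\label{thm:shimura}
Let $\mathbf{G}$ be a connected semisimple $\bb{Q}$-group, without $\bb{Q}$-factors compact at infinity, whose symmetric space $X$ is Hermitian of complex dimension $d$. Fix a prime $p$ and a tame level. Let $H_i$ be either $\tH_i$ or $\tH_i^{\BM}$. Then:
\begin{enumerate}
\item For $i>d$, we have $H_i=0$.
\item The module $H_d$ is nonzero and torsion-free over the Iwasawa algebra.
\item For $i<d$, we have $\codim H_i>d-i$.
\end{enumerate}
\end{mythm}
\begin{proof}
Take the level $K_p$ small, and let $Y=\Gamma\backslash X$ be one of the finitely many connected components at this level. By strong approximation, the closure $G$ of $\Gamma$ is open in $K_p$. The module $H_i$ is a finite direct sum of modules induced from the towers over these components. So it suffices to treat the tower over $Y$.

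As $K_p$ is small, it acts faithfully on the Lie algebra, and $\Gamma$ embeds with finite index in a neat congruence subgroup of the adjoint group. Thus $Y$ is finite \'etale over some $S$ as in \ref{para:inputs}, and its tower $(Y_n)$ is that of $\bb{L}|_Y$. Let $\Yb_n$ be the normalization of $\overline{S}$ in $Y_n$. The properties in \ref{para:inputs}.(2) pass to finite covers, so they hold for $(\Yb_n)$.

By \ref{para:inputs}.(1), (4) and \ref{prop:existence}, there is a dominant point over $S$, and hence over $Y$. So \ref{thm:criterion} applies. It shows that $\tH_i^{\BM}=0$ for $i>d$, that $\tH_d^{\BM}$ is torsion-free, and that (3) holds for $\tH_i$.

The boundaries $\Yb_n\setminus Y_n$ form a pointwise perfectoid tower of proper schemes of dimension $\leq d-1$. By \ref{thm:perfd}.(1), the colimit of their cohomology vanishes in degrees $\geq d$. With \ref{para:inputs}.(3), this shows that
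\[
\colim_nH^i_c(Y_n,\bb{Z}/p^k)\longrightarrow\colim_nH^i(\Yb_n,\bb{Z}/p^k)=\colim_nH^i(Y_n,\bb{Z}/p^k)
\]
is surjective for $i\geq d$. Dually, $\tH_i\to\tH_i^{\BM}$ is injective for $i\geq d$. Hence $\tH_i=0$ for $i>d$, and $\tH_d$ is torsion-free.

Let $P_\bullet$ be the chain complex, with coefficients in $\Zp[[G]]$, of a finite triangulation of the Borel-Serre compactification of $Y$ relative to its boundary. Its homology is $\tH^{\BM}_\bullet$, and the cohomology of its dual is $\tH_{2d-\bullet}$. So \ref{lem:duality} gives (3) for $\tH_i^{\BM}$.

Finally, $H_i$ has rank $0$ over $\Zp[[G]]$ for every $i\neq d$. Therefore $H_d$ has rank $(-1)^d\chi(Y)$, which is nonzero by \ref{para:inputs}.(4).
\end{proof}

\end{document}
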